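# Type FP is a quasi-isometry invariant of torsion-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a torsion-free group quasi-isometric to a group of type FP is itself of type FP. In particular, a torsion-free group quasi-isometric to a Poincaré duality group is a Poincaré duality group. We also prove Talelli's conjecture for all groups of type FP<sub>∞</sub>: finite Gorenstein cohomological dimension implies the existence of a finite-dimensional classifying space for proper actions. The proofs combine tensor powers of characteristic modules with an equivariant dimension bound for Rips complexes of arbitrary groups.

## 1. Introduction

Throughout, $R$ is a nonzero commutative ring. A group $G$ is of type FP over $R$ if it is of type $\mathrm{FP}_\infty$ over $R$ and $\mathrm{cd}_RG<\infty$. We say that $G$ has *no $R$-torsion* if the order of every finite subgroup is a unit in $R$. This is necessary for $\mathrm{cd}_RG<\infty$.

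Must a torsion-free group quasi-isometric to a group of type FP be of type FP? The difficulty is to show that its cohomological dimension is finite.

### Previous results

- Alonso [Al] proved that type $\mathrm{FP}_n$ is a quasi-isometry invariant. See [Ma] for general coefficients.
- Gersten [Ge] proved that quasi-isometric groups have equal cohomological dimension if both are of type FP. Sauer [Sa], building on Shalom [Sh], proved that $\mathrm{cd}_RG\le \mathrm{cd}_RH$ when $G$ coarsely embeds in $H$, *provided that $\mathrm{cd}_RG$ is finite*. They remove this proviso when $G$ is amenable and $\mathbb Q\subseteq R$.
- Li [Li] proved that duality and Poincaré duality are quasi-isometry invariants among groups already of type FP. Margolis [Ma] defined a coarse cohomological dimension, which agrees with $\mathrm{cd}_R$ when the latter is finite.
- Kropholler [Kr] and Kropholler–Mislin [KM] proved finite-dimensionality for $\mathrm{FP}_\infty$ groups in the hierarchy $\mathbf H\mathfrak F$. Some hypothesis is needed, as Thompson's group $F$ shows.

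Talelli [Ta, BDT] conjectured that three conditions on a group are equivalent: finite Gorenstein cohomological dimension $\mathrm{Gcd}_{\mathbb Z}G$, type $\Phi$, and the existence of a finite-dimensional model for $\underline EG$. Here *type $\Phi$* means that a $\mathbb ZG$-module has finite projective dimension whenever it does over every finite subgroup. The strongest result I know on the torsion-free case, due to Emmanouil and Talelli [ET], covers a hierarchically defined class containing $\mathbf{LH}\mathfrak F$.

### New results

**Theorem A.** *Let $G$ and $H$ be finitely generated groups, and suppose that $G$ has no $R$-torsion.*

1. *Let $n\ge1$. If $G$ is of type $\mathrm{FP}_n$ over $R$, $G$ coarsely embeds in $H$, and $\mathrm{cd}_RH\le n$, then $\mathrm{cd}_RG\le n$.*
2. *If $G$ is quasi-isometric to $H$ and $H$ is of type FP over $R$, then so is $G$, and $\mathrm{cd}_RG=\mathrm{cd}_RH$. If moreover $H$ is a duality group, or a Poincaré duality group, over $R$, then so is $G$.*

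Thus type FP is a quasi-isometry invariant of torsion-free groups, and type FP over $\mathbb Q$ is a quasi-isometry invariant of all finitely generated groups.

**Theorem B.** *For a group $G$ of type $\mathrm{FP}_\infty$ over $\mathbb Z$, the following are equivalent:*

1. *$\mathrm{Gcd}_{\mathbb Z}G<\infty$;*
2. *$G$ is of type $\Phi$;*
3. *$G$ has a finite-dimensional model for $\underline EG$.*

*Among such groups, these conditions are quasi-isometry invariant. They hold whenever $G$ has periodic cohomology after some steps.*

Both theorems rest on the next one. Call an $R$-projective $RG$-module a *lattice*. A *characteristic module* is a lattice $\Lambda$ of finite projective dimension over $RG$, together with an $R$-split $RG$-monomorphism $R\to\Lambda$. We say that $G$ satisfies $b_R(n)$ if every $RG$-module that is projective over all finite subgroups has projective dimension at most $n$.

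**Theorem C.** *Let $G$ be of type $\mathrm{FP}_n$ over $R$, with $n\ge1$. The following are equivalent:*

- *(a) $G$ has a characteristic module of projective dimension at most $n$.*
- *(b) For some lattice $L$, the $n$-th syzygy of $R$ is a stable retract of the $(n+1)$-st syzygy of $L$.*
- *(c) $G$ satisfies $b_R(n)$.*

I do not settle these questions for groups without the stated finiteness properties. I also do not prove that type F is invariant. For a torsion-free group quasi-isometric to one of type F, Theorem A gives a finitely dominated classifying space, so only Wall's finiteness obstruction remains.

### Method and credit

The starting point is the central device of Stergiopoulou [St, Proposition 2.5], which goes back to Cornick and Kropholler [CK]: tensor powers of $\Lambda/R$ undo the syzygy operation. We use it to double degrees repeatedly. This shows that a syzygy of degree $n2^t$ is carried by a Rips complex of scale only $O(t)$. We then show that the Rips complex of scale $r$ can be compressed equivariantly to dimension $e^{o(r)}$. The two estimates force finite-dimensionality.

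The compression uses Maurey's sampling method, exponentially shifted clustering [MPVX], and the finitary Gromov theorem [ST]. Related dimension bounds for free involutions appear in [F+]. Condition (b) is a form of Gélinas's delooping level [Gé]. I recall the broad strategy of killing high-degree classes carried by sparse subcomplexes from recent work on the Bass trace conjecture. I have no precise reference for it and use no result from it.

## 2. Notation

Tensor products are over $R$, with the diagonal action. The *stable category* is the category of $RG$-modules modulo maps that factor through projectives. A map is *stably split* if it has a left inverse there. Tensoring with a lattice preserves projectives, so a tensor product of stably split maps of lattices is stably split.

Let $I$ be the kernel of the augmentation $\epsilon:RG\to R$. The modules $T_i=RG\otimes I^{\otimes i}$, with differential
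$$x\otimes y_1\otimes\dots\otimes y_i\longmapsto \epsilon(x)\,y_1\otimes\dots\otimes y_i,$$
form a projective resolution of $R$. Hence $I^{\otimes m}\otimes L$ is an $m$-th syzygy of any lattice $L$.

Let $\Delta$ be the barycentric subdivision of the full simplex on the set $G$. It is a model for $\underline E\Gamma$ for every subgroup $\Gamma\le G$. Put
$$E_*=C_*(\Delta;R),\qquad K_0=R,\qquad K_m=\partial E_m\subseteq E_{m-1}\quad(m\ge1).$$

The oriented chain complex of the unsubdivided simplex is $\bigwedge^{*+1}RG$, and its differential is contraction with $\epsilon$. The exterior product followed by subdivision $\mathrm{sd}$ is therefore an equivariant chain map $T_*\to E_*$ over $R$. It induces $q_m:I^{\otimes m}\to K_m$, where
$$q_m(y_1\otimes\dots\otimes y_m)=\partial\,\mathrm{sd}(1\wedge y_1\wedge\dots\wedge y_m).\tag{1}$$

Let $S\subseteq G$ be finite and symmetric, with $1\in S$. The *Rips complex* $X_S$ has as simplices the finite nonempty sets $\sigma\subseteq G$ with $\sigma^{-1}\sigma\subseteq S$. Its points are the probability measures supported on such sets. After subdivision it is a $G$-subcomplex of $\Delta$, and $C_*(X_S)$ always denotes the resulting subcomplex of $E_*$.

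## 3. Compressing Rips complexes

**Proposition 3.1.** *For every $\varepsilon>0$ there is $N_0$ with the following property. Let $G$ be any group, let $S$ be as above, and let $N\ge\max(|S|,N_0)$. For every integer $m>N^\varepsilon$, the inclusion $\partial C_m(X_S)\to K_m$ extends to an $RG$-map $C_{m-1}(X_S)\to K_m$.*

We use two published results.

- **Shalom–Tao** [ST, Theorem 1.8]. For each $d>0$ there are $\kappa_0(d)$ and $h(d)$ such that the following holds. If a finite symmetric set $\Sigma\ni1$ in a group satisfies $|\Sigma^\kappa|\le\kappa^d$ for some integer $\kappa\ge\kappa_0(d)$, then $\langle\Sigma\rangle$ is virtually nilpotent of Hirsch length at most $h(d)$.
- A virtually polycyclic group of Hirsch length $h$ has an $h$-dimensional classifying space for proper actions [Lü2, Example 5.26].

We also need an estimate from [MPVX].

**Lemma 3.2.** *Let $Y_i=a_i+\xi_i$ for $1\le i\le J$, where the $a_i$ are real numbers and the $\xi_i$ are independent exponential variables of mean $\lambda$. For $s\ge1$, the probability that more than $s$ indices satisfy $Y_i\ge\max_jY_j-\lambda$ is at most $(1-e^{-1})^s\le e^{-s/3}$.*

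*Proof.* Assume $J>s$. Fix a set $D$ of $s$ indices, condition on the other variables, and let $y$ be their maximum. Up to a null event, $D$ indexes the $s$ largest values exactly when $Y_i>y$ for all $i\in D$. In that case, the event in the lemma says that also $Y_i\le y+\lambda$ for all $i\in D$. Now
$$\Pr(y<Y_i\le y+\lambda)\le(1-e^{-1})\Pr(Y_i>y).$$
Multiply over $i\in D$, integrate, and sum over $D$. ∎

*Proof of Proposition 3.1.* Write $X=X_S$. Assume $N\ge3$, and put
$$\ell=\log N,\qquad \kappa=\lceil N^{\varepsilon/7}\rceil,\qquad \delta=\frac1{6\kappa}.$$

**Step 1: a pseudometric.** For $\mu,\nu\in X$, set
$$\rho(\mu,\nu)=\sup_{g\in G}|\mu(gS)-\nu(gS)|.$$
This is a continuous $G$-invariant pseudometric.

Suppose that $\mu$ is supported on a simplex $\sigma$. Pick $x\in\sigma$ and $y\in\operatorname{supp}\nu$. Since $(g\nu)(gyS)=1$,
$$\rho(\mu,g\nu)<1\quad\Longrightarrow\quad gy\in\sigma S\subseteq xS^2.\tag{2}$$
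In particular, at most $N^2$ elements $g$ satisfy $\rho(\mu,g\nu)<1$.

**Step 2: small nets.** For $0<\eta\le1$, put $a(\eta)=3\ell^2/\eta^2$. We claim that there is a set $\mathcal N_\eta\subseteq X$ of size at most $e^{a(\eta)}$ such that every point of $X$ is within $\eta$ of $G\mathcal N_\eta$.

Given $\mu$, translate it so that $1\in\operatorname{supp}\mu\subseteq S$. Let $\nu\in X$ be the empirical measure of $j=\lceil2\ell/\eta^2\rceil$ independent samples from $\mu$. Both $\mu(gS)$ and $\nu(gS)$ vanish unless $g\in S^2$. Hoeffding's inequality gives
$$\Pr\big(\rho(\mu,\nu)>\eta\big)\le 2N^2e^{-2j\eta^2}\le2N^{-2}<1.$$
There are at most $N^j\le e^{a(\eta)}$ empirical measures of $j$ points of $S$. Those lying in $X$ form the required net.

**Step 3: an invariant cover of small multiplicity.** Write $\mathcal N_\delta=\{c_1,\dots,c_J\}$ and set
$$f_i(\mu)=\inf_g\rho(\mu,gc_i).$$
These functions are $G$-invariant and $1$-Lipschitz, and $\min_if_i\le\delta$. Put
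$$\theta=\frac{\delta}{6a(\delta)},\qquad s=\lceil3a(\theta)\rceil+3\le3000(\ell/\delta)^6.$$
Take independent exponential variables $\xi_i$ of mean $3\theta$, and set $u_i=\xi_i-f_i$ and $u=\max_iu_i$.

The probability that some $\xi_i$ exceeds $\delta$ is at most $Je^{-2a(\delta)}<1/2$. By Lemma 3.2, the probability that some $\nu\in\mathcal N_\theta$ has more than $s$ indices with $u_i(\nu)\ge u(\nu)-3\theta$ is at most $e^{a(\theta)-s/3}<1/2$. Fix values of the $\xi_i$ for which neither event occurs.

The open $G$-invariant sets
$$U_i=\{\mu: u_i(\mu)>u(\mu)-\theta\}$$
cover $X$. Given $\mu$, choose $\nu\in G\mathcal N_\theta$ within $\theta$ of it. If $\mu\in U_i$, then $u_i(\nu)>u(\nu)-3\theta$. So the cover has multiplicity at most $s$. Since $u\ge-\delta$ and $\xi_i\le\delta$, we also have $f_i<2\delta+\theta<3\delta$ on $U_i$.

**Step 4: the nerve and its stabilizers.** Put
$$\Sigma_i=\{g:\rho(gc_i,c_i)<6\delta\},\qquad \Gamma_i=\langle\Sigma_i\rangle.$$
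The set $\Sigma_i$ is symmetric and contains $1$. Every element of $\Sigma_i^\kappa$ moves $c_i$ by less than $6\kappa\delta=1$. Hence (2) gives
$$|\Sigma_i^\kappa|\le N^2\le\kappa^{14/\varepsilon}.$$
For $N_0$ large, the Shalom–Tao theorem shows that $\Gamma_i$ is finitely generated and virtually nilpotent, of Hirsch length at most $h=h(14/\varepsilon)$. Since $s=O(N^{6\varepsilon/7}\log^6N)$, we may also assume that $s+h\le N^\varepsilon$.

For a coset $\gamma\in G/\Gamma_i$, define
$$U_{i,\gamma}=\{\mu\in U_i:\rho(\mu,gc_i)<3\delta\text{ for some }g\in\gamma\}.$$
For fixed $i$, these open sets cover $U_i$. They are disjoint by the definition of $\Sigma_i$.

Let $Z$ be the nerve of the family $\{U_{i,\gamma}\}$. Then $\dim Z<s$. The vertices of a simplex have distinct indices $i$. So the stabilizer of a simplex fixes it pointwise and lies in a conjugate of some $\Gamma_i$.

Restrict the functions $\max(0,u_i-u+\theta)$ to the sets $U_{i,\gamma}$, extend by zero, and normalize. This gives an equivariant partition of unity. By (2), each simplex of $X$ meets only finitely many $U_{i,\gamma}$. We therefore obtain a continuous $G$-map $X\to Z$.

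**Step 5: conclusion.** Let $V$ be an $RG$-module and let $\Gamma$ be a simplex stabilizer of $Z$. There is a model for $\underline E\Gamma$ of dimension at most $h$. So $E_*$ is $R\Gamma$-chain homotopy equivalent to a complex of length at most $h$, and $\operatorname{Hom}_{R\Gamma}(E_*,V)$ has no cohomology above degree $h$.

Each complex $\operatorname{Hom}_{RG}(C_p(Z)\otimes E_*,V)$ is a product of such complexes. Filtering by $p$ gives
$$H^m\operatorname{Hom}_{RG}(C_*(Z)\otimes E_*,V)=0\qquad\text{for }m\ge s+h.$$

The inclusion $X\to\Delta$ factors equivariantly through $Z\times\Delta$. By equivariant cellular approximation, every $m$-cocycle in $\operatorname{Hom}_{RG}(E_*,V)$ therefore restricts to a coboundary on $C_*(X)$.

Apply this with $V=K_m$ to the cocycle $\partial:E_m\to K_m$. We obtain an $RG$-map $\phi:C_{m-1}(X)\to K_m$ with $\phi\partial=\partial$ on $C_m(X)$. This is the required extension. ∎

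## 4. Doubling, and the proof of Theorem C

**Proposition 4.1.** *Suppose that $G$ is of type $\mathrm{FP}_n$ over $R$, with $n\ge1$, and satisfies (b). Let $M$ be a finitely generated $n$-th syzygy of $R$. Then there are an integer $m\ge1$, a lattice $Q$, a Rips complex $X_S$, and a stably split map*
$$\sigma:M\to I^{\otimes m}\otimes Q$$
*such that $(q_m\otimes1)\sigma$ factors through $C_{m-1}(X_S)\otimes Q$.*

*Proof.* The module $M$ is a lattice, and there is a stable isomorphism $\alpha:M\to I^{\otimes n}$. By (b), $I^{\otimes n}$ is a stable retract of $I^{\otimes n}\otimes(I\otimes L)$. Applying this $n$ times shows that it is a stable retract of $I^{\otimes 2n}\otimes L^{\otimes n}$. So there is a stably split $RG$-map
$$w:M\to M\otimes M\otimes L^{\otimes n}.$$

Put $Q_t=L^{\otimes n(2^t-1)}$. Define stably split maps
$$w_t:M\to M^{\otimes2^t}\otimes Q_t$$
as follows. The map $w_0$ is the identity. To obtain $w_{t+1}$, follow $w_t$ by $w^{\otimes2^t}\otimes1$ and move all factors $L$ to the right.

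We now track supports. Below, a tensor product of $R$-submodules means the span of the corresponding pure tensors.

The group $G$ is finitely generated. Let $B_r$ be the ball of radius $r$ about $1$ in a word metric, and let $I_r$ consist of the elements of $I$ supported in $B_r$. Choose a finitely generated $R$-submodule $M_0$ that generates $M$ over $RG$, and put $M_r=\sum_{g\in B_r}gM_0$.

Since $M_0$ is finitely generated, there is an integer $c\ge1$ with
$$w(M_0)\subseteq M_c\otimes M_c\otimes L^{\otimes n},\qquad \alpha(M_0)\subseteq I_c^{\otimes n}.$$
By equivariance, for every $r$,
$$w(M_r)\subseteq M_{r+c}\otimes M_{r+c}\otimes L^{\otimes n},\qquad \alpha(M_r)\subseteq I_{r+c}^{\otimes n}.$$
Induction on $t$ gives $w_t(M_0)\subseteq M_{ct}^{\otimes2^t}\otimes Q_t$.

Set
$$m=n2^t,\quad r=c(t+1),\quad S=B_{2r},\quad Q=Q_t,\quad \sigma=(\alpha^{\otimes2^t}\otimes1)w_t.$$
Then $\sigma$ is stably split and $\sigma(M_0)\subseteq I_r^{\otimes m}\otimes Q$.

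The set $B_r$ is a simplex of $X_S$. By (1), the map $(q_m\otimes1)\sigma$ therefore sends $M_0$ into $\partial C_m(X_S)\otimes Q$. This is an $RG$-submodule of $K_m\otimes Q$, because $Q$ is $R$-flat. Hence it contains the image of all of $M$.

Let $b=|B_1|+1$ and $N=b^{2c(t+1)}\ge|S|$. Choose $\varepsilon>0$, independent of $t$, with $b^{2c\varepsilon}=\sqrt2$. For large $t$ we have $N\ge N_0$ and
$$N^\varepsilon=2^{(t+1)/2}<m.$$
Proposition 3.1 now gives the factorization. ∎

*Proof of Theorem C.*

(a)⇒(b). Let $L=\Lambda/R$, which is a lattice. In the exact sequence
$$0\to I^{\otimes n}\to I^{\otimes n}\otimes\Lambda\to I^{\otimes n}\otimes L\to0,$$
the middle term is an $n$-th syzygy of $\Lambda$, so it is projective. Thus $I^{\otimes n}$ is an $(n+1)$-st syzygy of $L$.

(b)⇒(c). Let $A$ be projective over every finite subgroup. In particular, $A$ is a lattice. For finite $F$, the module $A\otimes R[G/F]\cong\operatorname{Ind}_F^GA$ is projective. So $A\otimes T_*\to A\otimes E_*$ is a map between projective resolutions of $A$ lifting the identity. It follows that $1_A\otimes q_m$ is a stable isomorphism.

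With the notation of Proposition 4.1, the composite
$$A\otimes M\to A\otimes I^{\otimes m}\otimes Q\to A\otimes K_m\otimes Q$$
is therefore stably split. It also factors through the projective module $A\otimes C_{m-1}(X_S)\otimes Q$. Hence $A\otimes M$ is stably zero, that is, projective. It is an $n$-th syzygy of $A$, so $\operatorname{pd}_{RG}A\le n$.

(c)⇒(a). For a set $Y$, let $\mathcal B(Y)$ be the module of functions $Y\to R$ with finite image. It is $R$-free, by Nöbeling's theorem [Nö] and base change from $\mathbb Z$. For a finite subgroup $F$, the $RF$-module $\mathcal B(G)$ is induced from the trivial subgroup, with fibre $\mathcal B(G/F)$, so it is free. By (c), it has projective dimension at most $n$ over $RG$. The inclusion of the constant functions is split over $R$ by evaluation at $1$. ∎

## 5. Quasi-isometries

The next lemma is a version of the induction procedure of Shalom, Sauer and Li.

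**Lemma 5.1.** *Let $\varphi:G\to H$ be a coarse embedding of finitely generated groups. If $H$ has a characteristic module $\Lambda$ of projective dimension at most $n$, then so does $G$.*

*Proof.* Use left-invariant word metrics. Let $\mathcal M\subseteq\mathcal B(G\times H)$ consist of the functions on whose support $d(\varphi(g),h)$ is bounded. Right translation gives commuting actions of $G$ and $H$ on $\mathcal M$.

The sets $\{(g,\varphi(g)b):g\in G\}$, for $b\in H$, partition $G\times H$. The permitted supports are exactly those meeting finitely many of these sets, and $H$ permutes the sets freely and transitively. So $\mathcal M$ is a free $RH$-module, induced from the $R$-module $\mathcal B(G)$. Summation over $h$ identifies its $H$-coinvariants with $\mathcal B(G)$, equivariantly for $G$.

For each $h\in H$, choose $\psi(h)\in G$ minimizing $d(\varphi\psi(h),h)$. The sets
$$\{(\psi(h)a,h): d(h,\varphi(G))=j\},\qquad a\in G,\ j\ge0,$$
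also partition $G\times H$. Since $\varphi$ is a coarse embedding, the permitted supports are again exactly those meeting finitely many parts. The group $G$ freely permutes the labels $a$, so $\mathcal M$ is a free $RG$-module.

It follows that $\Theta(V)=(\mathcal M\otimes V)_H$ is an exact functor from $RH$-modules to $RG$-modules that preserves projectives. As an $R$-module, $\Theta(V)$ is naturally $\mathcal B(G)\otimes V$. Hence $\Theta(\Lambda)$ is a lattice of projective dimension at most $n$, and
$$R\to\mathcal B(G)=\Theta(R)\to\Theta(\Lambda)$$
is $R$-split. ∎

*Proof of Theorem A.* In (1), $R$ itself is a characteristic module for $H$. By Lemma 5.1 and Theorem C, $G$ satisfies $b_R(n)$. Since $G$ has no $R$-torsion, $R$ is projective over every finite subgroup. So $\mathrm{cd}_RG\le n$.

In (2), $G$ is of type $\mathrm{FP}_\infty$ over $R$ by [Al, Ma]. By (1) it is of type FP. Now that both groups are of type FP, the equality of dimensions follows from [Sa], and the statements on duality follow from [Li]. ∎

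Theorem C also shows that finite dimension is redundant in the usual characterization of Poincaré duality groups. In particular, it applies to the coarse Poincaré duality groups of [Ma].

**Corollary 5.2.** *Let $R$ be $\mathbb Z$ or a field, and let $G$ be of type $\mathrm{FP}_\infty$ over $R$ with no $R$-torsion. Suppose that $H^i(G;RG)$ is isomorphic to $R$ as an $R$-module for $i=n\ge1$, and vanishes otherwise. Then $G$ is an $n$-dimensional Poincaré duality group over $R$.*

*Proof.* It suffices to show that $\mathrm{cd}_RG\le n$. Apply $\operatorname{Hom}_{RG}(-,RG)$ to a resolution of $R$ by finitely generated free modules, and twist by the inverse of the character $H^n(G;RG)$. This gives a complex $P^0\to P^1\to\cdots$ of free modules whose only cohomology is the trivial module $R$, in degree $n$.

In the sequence of coboundaries and cocycles $0\to B^n\to Z^n\to R\to0$, we have $\operatorname{pd}B^n\le n-1$. By the horseshoe lemma, $R$ and $Z^n$ have a common $n$-th syzygy. But $Z^n$ is a first syzygy of the lattice $B^{n+1}$. So (b) holds, and Theorem C applies. ∎

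## 6. Groups with torsion

For a finite subgroup $F\le G$, write $W_GF=N_G(F)/F$. We use four published results.

- **Lück** [Lü1, Theorem 1.10; Lü2, §5.4]. If the finite subgroups of $G$ have bounded order, and for some $d$ all the groups $W_GF$ satisfy $b_{\mathbb Z}(d)$, then $G$ has a finite-dimensional model for $\underline EG$.
- **Kropholler** [Kr, §5]. If $G$ is of type $\mathrm{FP}_\infty$ over $\mathbb Z$ and $\mathrm{cd}_{\mathbb Q}G<\infty$, then its finite subgroups have bounded order.
- **Brown's criterion** [Br, Theorem 2.2], with coefficients in $R$. Suppose that a group acts on a contractible complex with finite stabilizers, and that the complex is an increasing union of cocompact invariant subcomplexes. If the reduced $R$-homology of each of these dies in a later one, then the group is of type $\mathrm{FP}_\infty$ over $R$.
- **Jensen** [Je]. Over a countable ring, flat modules have projective dimension at most $1$.

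**Lemma 6.1.** *Let $k=\mathbb F_p$. Suppose that $G$ is of type $\mathrm{FP}_\infty$ over $k$ and has a characteristic module over $k$. If $x\in G$ has order $p$, then $W_G\langle x\rangle$ is of type $\mathrm{FP}_\infty$ over $k$.*

*Proof.* Take $R=k$, and let $\mathcal D$ be the bounded derived category of all $kG$-modules. The sequences $0\to K_{j+1}\to E_j\to K_j\to0$ define morphisms $\gamma_j:K_j\to K_{j+1}[1]$. Their composites give morphisms $\omega_j:k\to K_j[j]$.

**Step 1: $\omega_j=0$ for large $j$.** The complex $\Delta$ is equivariantly contractible for each finite subgroup. So every $\gamma_j$ restricts to zero on finite subgroups.

Take $n,M,m,Q,\sigma$ as in Proposition 4.1. The module $C_{m-1}(X_S)\otimes Q$ is a sum of modules induced from finite subgroups. Shapiro's lemma therefore gives
$$(\gamma_mq_m\otimes1_Q)\,\sigma=0.$$

Pass to the Verdier quotient of $\mathcal D$ by the tensor ideal of bounded complexes of projectives. There $M\cong k[-n]$ and $I^{\otimes m}\cong k[-m]$, and $\gamma_mq_m$ corresponds, up to shift and sign, to $\omega_{m+1}$. Thus $\sigma$ gives a split monomorphism $\sigma':k\to Q[n-m]$ with
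$$(1\otimes\sigma')\,\omega_{m+1}=(\omega_{m+1}\otimes1)\,\sigma'=0.$$
So $\omega_{m+1}$ vanishes in the quotient. In $\mathcal D$ it then factors through a bounded complex $P$ of projectives. For $j>m$, the morphism $\omega_j$ factors through a map $P\to K_j[j]$, and such maps vanish for large $j$.

**Step 2: for each $S$ there is $S'\supseteq S$ such that $\widetilde C_*(X_S)\to\widetilde C_*(X_{S'})$ is zero in $\mathcal D$.** Here $\widetilde C_*$ denotes the augmented chain complex.

Choose $j\ge1$ with $\omega_j=0$, and let $Y$ be the $(j-1)$-skeleton of $\Delta$. Then $\widetilde C_*(Y)\simeq K_j[j-1]$, and the inclusion $k[-1]\to\widetilde C_*(Y)$ represents $\pm\omega_j[-1]=0$. For the join we have
$$\widetilde C_*(X_S*Y)=\widetilde C_*(X_S)\otimes\widetilde C_*(Y)[1].$$
Hence the inclusion $X_S\to X_S*Y$ induces zero in $\mathcal D$.

The join is a proper $G$-complex of some finite dimension $e$. So the inclusion $X_S\to\Delta$ extends to a cellular $G$-map $X_S*Y\to\Delta^{(e)}$. Consequently $\widetilde C_*(X_S)\to\widetilde C_*(\Delta^{(e)})$ is zero in $\mathcal D$.

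The bounded complex $\widetilde C_*(X_S)$ consists of modules of type $\mathrm{FP}_\infty$. It therefore has a projective resolution that is finitely generated in each degree. A null-homotopy from this resolution to $\widetilde C_*(\Delta^{(e)})$ has finitely many nonzero components, each with finitely generated image. So it takes values in some $\widetilde C_*(X_{S'})$.

**Step 3: Smith theory.** Let $X_S^x$ be the fixed subcomplex of $x$. The quotient $\widetilde C_*(X_S)/\widetilde C_*(X_S^x)$ is a bounded complex of free $k\langle x\rangle$-modules. In Tate hypercohomology we thus have, naturally in $S$,
$$\widehat H^0\big(\langle x\rangle;\widetilde C_*(X_S)\big)\cong\bigoplus_i\widehat H^{i}(\langle x\rangle;k)\otimes\widetilde H_i(X_S^x;k).$$
Every $\widehat H^i(\langle x\rangle;k)$ is nonzero. By Step 2, the map $\widetilde H_*(X_S^x;k)\to\widetilde H_*(X_{S'}^x;k)$ is zero.

The group $W_G\langle x\rangle$ acts on the contractible complex $\Delta^x$ with finite stabilizers. It acts cocompactly on each $X_S^x$, because $(G/F)^x$ has finitely many $N_G\langle x\rangle$-orbits when $F$ is finite. Brown's criterion finishes the proof. ∎

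**Lemma 6.2.** *Let $k=\mathbb F_p$ or $\mathbb Q$, and let $n\ge1$. Suppose that $G$ is of type $\mathrm{FP}_\infty$ over $k$ and has a characteristic module over $k$ of projective dimension at most $n$. If $H\le G$ and $F$ is a finite normal subgroup of $H$, then $H/F$ satisfies $b_k(n)$.*

*Proof.* We use induction on $|F|$, for all such $G$ at once.

Suppose first that $|F|$ is invertible in $k$. Let $A$ be a $k[H/F]$-module that is projective over all finite subgroups. Then $A$ is projective over all finite subgroups of $H$. By Mackey's formula, $\operatorname{Ind}_H^GA$ is projective over all finite subgroups of $G$, so it has projective dimension at most $n$ by Theorem C. Its restriction to $H$ has $A$ as a summand, so $\operatorname{pd}_{kH}A\le n$. Taking $F$-coinvariants is exact and preserves projectives. Hence $\operatorname{pd}_{k[H/F]}A\le n$.

Now suppose that $k=\mathbb F_p$ and $p$ divides $|F|$. The number of elements of order $p$ in $F$ is congruent to $-1$ modulo $p$. So one such element $x$ has an $H$-conjugacy class of size prime to $p$. Put $H_1=C_H(x)$.

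By Lemma 6.1, $W_G\langle x\rangle$ is of type $\mathrm{FP}_\infty$ over $k$. It is quasi-isometric to $N_G\langle x\rangle$, so it coarsely embeds in $G$. By Lemma 5.1, it has a characteristic module of projective dimension at most $n$.

Apply the inductive hypothesis to its subgroup $H_1/\langle x\rangle$ and the finite normal subgroup $(F\cap H_1)/\langle x\rangle$. We find that $H_1/(F\cap H_1)$ satisfies $b_k(n)$. This group has finite index prime to $p$ in $H/F$. Every $k[H/F]$-module is a summand of the module induced from its restriction to such a subgroup, so $H/F$ satisfies $b_k(n)$. ∎

*Proof of Theorem B.* Condition (1) is equivalent to the existence of a characteristic module over $\mathbb Z$ [BDT; St, Theorem 0.1]. The implications (3)⇒(2)⇒(1) hold for all groups [Ta, BDT].

Assume (1), and let $\Lambda$ be a characteristic module of projective dimension at most $n$, with $n\ge1$. For every prime field $k$, the module $k\otimes_{\mathbb Z}\Lambda$ is a characteristic module over $k$ with the same bound. Theorem C gives $\mathrm{cd}_{\mathbb Q}G\le n$. By Kropholler's theorem, the finite subgroups of $G$ have bounded order.

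Let $W=W_GF$, and let $A$ be a $\mathbb ZW$-module that is projective over all finite subgroups. Then $A$ is $\mathbb Z$-free, and Lemma 6.2 gives $\operatorname{pd}_{kW}(k\otimes_{\mathbb Z} A)\le n$ for every prime field $k$. Hence
$$\operatorname{Tor}_i^{\mathbb ZW}(V,A)=0\qquad(i>n)$$
whenever $V$ is killed by a prime or is a $\mathbb Q$-vector space.

By extensions and direct limits, this holds for all $\mathbb Z$-torsion modules $V$. The sequence $0\to V\to V\otimes\mathbb Q\to V\otimes\mathbb Q/\mathbb Z\to0$ then gives it for torsion-free $V$, and hence for all $V$. So $A$ has flat dimension at most $n$.

Since $\mathbb ZW$ is countable, $\operatorname{pd}_{\mathbb ZW}A\le n+1$. Thus every $W_GF$ satisfies $b_{\mathbb Z}(n+1)$, and Lück's theorem gives (3).

Quasi-isometry invariance follows from Lemma 5.1.

Finally, periodic cohomology after some steps means that, for some $d\ge1$, the functors $H^i(G;-)$ and $H^{i+d}(G;-)$ are naturally isomorphic for all large $i$. For large $n$ we then have
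$$\operatorname{Ext}^1_{\mathbb ZG}(I^{\otimes n},-)\cong\operatorname{Ext}^1_{\mathbb ZG}(I^{\otimes(n+d)},-).$$
Modules with isomorphic $\operatorname{Ext}^1$ functors are stably isomorphic, by the Hilton–Rees theorem [HR]. So (b) holds with $L=I^{\otimes(d-1)}$, and Theorem C gives (1). ∎
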